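\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\wis}[1]{\operatorname{\mathtt{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Noncommutative blow-ups, flips and \\ the derived category of a minimal threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

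\begin{document}
\sloppy

\begin{abstract}
The blow-up of a $3$-dimensional Sklyanin algebra in its augmentation ideal is a sheaf of orders whose derived direct image is the algebra itself. We construct such a blow-up for every Cohen-Macaulay maximal order on a threefold and every Mori extraction of its center. For orders in matrix algebras we also pass through flips. This proves, in dimension three, the conjecture of Bondal and Orlov that minimal models have minimal derived categories: if $X$ is a smooth projective threefold with $K_X$ nef, then $D^b(X)$ is a semi-orthogonal component of $D^b(Y)$ for every smooth projective $Y$ birational to $X$. Likewise, a crepant resolution of a threefold singularity, commutative or not, embeds in each of its projective resolutions.
\end{abstract}

\maketitle

\section{Introduction}

Orders of finite global dimension serve as resolutions of their singular centers, see \cite{VdBnc}. A basic example is a $3$-dimensional Sklyanin algebra $A$ at a torsion point. When the order of this point is prime to $3$, K. De Laet and L. Le Bruyn \cite{DLLB} blow up the augmentation ideal of $A$ and obtain a sheaf of orders $\Bc$ on a partial resolution $\pi$ of the center. One has $R\pi_* \Bc = A$ (Remark~\ref{sklyanin}), so the derived category of $A$ sits inside that of its blow-up. This raises two questions. Can every order on a threefold be blown up in this way, and which resolution of a threefold is the smallest? The minimal model program for orders is available at the level of ramification data \cite{CI}, \cite{eleven}, but little is known about the orders themselves in dimension three, see \cite{CI3} and the questions in \cite[\S 1]{eleven}.

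The second question is a well-known problem for commutative varieties as well. A. Bondal and D. Orlov \cite{BO1}, \cite{BO2} conjectured that the minimal model program minimizes the derived category, so that the derived category of a smooth minimal model, or of a crepant resolution, embeds in that of any other smooth model. Y. Kawamata \cite{KaLog}, \cite{KaSurvey} extended the conjecture to orbifolds and A. Kuznetsov \cite{Ku} to noncommutative resolutions. In dimension three, flops are known to induce equivalences \cite{Br}, \cite{Chen}, \cite{KaDK}, \cite{VdBflop}, and toric flips and some other special flips have been treated \cite{KaFrancia}, \cite{KaLog}, \cite{AC}. To our knowledge, general flips, and with them the conjecture, have remained open. The difficulty is that the minimal model program leads from one smooth threefold to another through singular ones. We will prove the conjecture by carrying a sheaf of orders along.

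A \emph{threefold} is a normal quasi-projective complex variety of dimension $3$. A \emph{CM order} on a threefold $X$ is a sheaf $\Ac$ of maximal $\Oc_X$-orders in a central simple $\C(X)$-algebra $\Sigma$ which is Cohen-Macaulay as an $\Oc_X$-module. It is \emph{split} if $\Sigma$ is a matrix algebra, that is, if $\Ac = \sEnd(M)$ for a reflexive sheaf $M$. It is \emph{regular} if its stalks at closed points have global dimension $3$. We denote by $\wis{perf} \Ac$ the category of perfect complexes of right $\Ac$-modules, which for regular $\Ac$ is the bounded derived category $D^b(\Ac)$ of coherent modules. We write
\[
\Ac \preceq \Bc \qquad \text{if there is a fully faithful exact functor} \qquad \wis{perf} \Ac \longrightarrow \wis{perf} \Bc .
\]
If $Y$ is birational to $X$ and $e_D$ is the ramification index of $\Sigma$ along a prime divisor $D \subset Y$, we put $\Delta_Y = \sum (1-\frac{1}{e_D}) D$. This divisor is zero in the split case. Our first result extends the blow-up of the Sklyanin algebra to all CM orders.

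\begin{theorem} \label{blowup}
Let $\Ac$ be a CM order in $\Sigma$ on a threefold $X$ and let $f : Y \to X$ be a projective birational morphism of threefolds. Assume that either
\begin{enumerate}
\item $f$ is small, that is, it contracts no divisor, or
\item the exceptional locus of $f$ is a prime divisor $E$, the divisors $E$ and $K_Y+\Delta_Y$ are $\Q$-Cartier, $-E$ is $f$-ample and $-(K_Y+\Delta_Y)$ is $f$-nef.
\end{enumerate}
Then there is a CM order $\Bc$ in $\Sigma$ on $Y$ with $Rf_* \Bc = \Ac$. In particular $\Ac \preceq \Bc$.
\end{theorem}

The order $\Bc$ is selected by a slope condition along $E$. This idea is modelled on the optimal extensions of reflexive sheaves of X. Chen and S. Sun \cite{CS}, who treat the blow-up of a smooth point, and it goes back to S. Langton \cite{La}.

Next we consider flips and flops, for which there is no morphism to pull back along.

\begin{theorem} \label{flip}
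Let $Y \to Z \leftarrow X$ be small projective birational morphisms of threefolds. Assume that $X$ and $Y$ have terminal singularities and that $-K_Y$ and $K_X$ are nef over $Z$. Then for every split CM order $\Ac$ on $X$ there is a split CM order $\Bc$ on $Y$ with $\Ac \preceq \Bc$.
\end{theorem}

The proof uses an approximation argument in the style of O. Iyama and M. Wemyss \cite{IW}, and a tilting construction as in M. Van den Bergh's work \cite{VdBflop}, with iterated universal extensions as in \cite{HP}. The new point is to form these extensions with the powers of the canonical sheaf, in decreasing order. This makes the resulting order on $Z$ Cohen-Macaulay, so that Theorem~\ref{blowup} applies to it. The classification of flips is not used. Combining the two theorems we obtain our main result.

\begin{theorem} \label{main}
Let $X$ and $Y$ be threefolds which are projective and birational over a quasi-projective variety $S$. Assume that $Y$ is $\Q$-factorial and terminal and carries a split regular order $\Bc$, for example that $Y$ is smooth and $\Bc = \Oc_Y$. Assume also that either
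\begin{enumerate}
\item $X$ is obtained from $Y$ by a finite sequence of Mori divisorial contractions, flips and flops over $S$, or
\item $X$ has canonical singularities and $K_X$ is nef over $S$.
\end{enumerate}
Then $\Ac \preceq \Bc$ for every split CM order $\Ac$ on $X$. In particular, if $X$ and $Y$ are smooth and $K_X$ is nef over $S$, there is a fully faithful functor $D^b(X) \to D^b(Y)$.
\end{theorem}

The consequences for crepant resolutions and for orbifolds are collected in Corollary~\ref{cor}. We do not prove Theorem~\ref{flip} for non-split orders. Nor do we prove Kawamata's conjecture for pairs with $K_X \leq K_Y$ which are not related as in Theorem~\ref{main}.

\section{Blow-ups and slopes}

An order on a normal variety is maximal if and only if it is reflexive and maximal at the generic point of every prime divisor \cite{AG}. Let $\Lambda$ be a maximal order over the discrete valuation ring of a prime divisor $D$, with radical $\mathfrak{P}$. Then $\mathfrak{P}$ is invertible, $\mathfrak{P}^{e_D}$ is generated by a uniformizer of $D$, and every right $\Lambda$-lattice in $\Sigma$ has the form $u\Lambda$ with $u \in \Sigma^*$. As the residue characteristic is zero, the dual of $\Lambda$ with respect to the reduced trace form is $\mathfrak{P}^{1-e_D}$. See \cite{Re} and \cite{CK} for these facts.

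\begin{lemma} \label{functor}
Let $f : Y \to X$ be projective and birational and let $\Ac$ and $\Bc$ be orders with $Rf_* \Bc = \Ac$. Then $\Ac \preceq \Bc$. If $X$ is covered by affine opens $V$ such that $\Bc$ generates $\wis{perf}(\Bc|_{f^{-1}V})$ as a thick subcategory, then $\wis{perf} \Ac$ and $\wis{perf} \Bc$ are equivalent.
\end{lemma}

\begin{proof}
The functor $Lf^* = f^{-1}(-) \otimes^L_{f^{-1}\Ac} \Bc$ preserves perfect complexes and is left adjoint to $Rf_*$. The unit of the adjunction is an isomorphism on $\Ac$. The question being local on $X$, it is an isomorphism on all perfect complexes. Under the extra assumption, $Rf_*Q$ is perfect and $Lf^*Rf_*Q \to Q$ is an isomorphism for every perfect $Q$, because both statements are local on $X$ and hold for $Q = \Bc$.
\end{proof}

For a closed point $x \in X$ we put $Y_x = Y \times_X \wis{spec} \Oc_{X,x}$. Local cohomology sheaves with support in a closed subset $C$ are denoted by $\mathcal{H}^i_C$.

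\begin{lemma} \label{depth}
Let $f : Y \to X$ be a projective birational morphism of threefolds. Let $\Ac$ be a CM order on $X$ and $\Bc$ a maximal order on $Y$ such that $Rf_*\Bc = \Ac$ at all non-closed points of $X$. Assume that for every closed point $x$ whose fiber $C$ has dimension $2$ we have
\begin{itemize}
\item[(a)] $H^0(Y_x - \Xi, \mathcal{H}^1_C(\Bc)) = 0$ for every finite set $\Xi$ of closed points of $C$,
\item[(b)] $H^2(Y_x,\Bc) = 0$.
\end{itemize}
Then $\Bc$ is a CM order and $Rf_* \Bc = \Ac$.
\end{lemma}

\begin{proof}
Fix a closed point $x$ with fiber $C$. If $\dim C \leq 1$, then (a) and (b) hold automatically. Indeed, (b) is clear, and $\mathcal{H}^1_C(\Bc) = 0$ because $\Bc$ is reflexive and $C$ has codimension at least $2$. So we may use (a) and (b) in all cases.

Let $U$ be the punctured spectrum of $\Oc_{X,x}$ and $V = Y_x - C$. As $\Ac_x$ has depth $3$,
\[
H^0(V,\Bc) = H^0(U,\Ac) = \Ac_x \qquad \text{and} \qquad H^1(V,\Bc) = H^1(U,\Ac) = 0 .
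\]
Since $\Bc$ is torsion free, (a) says that $H^1_{C-\Xi}(Y_x - \Xi,\Bc) = 0$. Taking $\Xi = \emptyset$, the long exact sequence of local cohomology gives $H^0(Y_x,\Bc) = \Ac_x$ and $H^1(Y_x,\Bc) = 0$. Together with (b) this proves $Rf_*\Bc = \Ac$ at $x$.

The group $H^2_C(Y_x,\Bc)$ lies between $H^1(V,\Bc)$ and $H^2(Y_x,\Bc)$ in the same sequence, so it vanishes. For a closed point $y \in C$ the exact sequence
\[
H^1_{C - y}(Y_x - y,\Bc) \longrightarrow H^2_y(\Bc) \longrightarrow H^2_C(Y_x,\Bc)
\]
now gives $H^2_y(\Bc) = 0$. As $\Bc$ is reflexive, it has depth $3$ at $y$.
\end{proof}

\vskip 3mm
\noindent
{\bf Proof of Theorem~\ref{blowup} :} If $f$ is small, let $\Bc$ be the maximal order having the same stalks as $\Ac$ at all prime divisors, and apply Lemmas~\ref{depth} and~\ref{functor}.

In the second case, a maximal order on $Y$ which equals $\Ac$ outside $E$ is determined by its stalk at the generic point of $E$, and this stalk can be any maximal order. To choose it, let $x$ be the generic point of $f(E)$ and replace $X$ by $\wis{spec} \Oc_{X,x}$ and $Y$ by its base change. These now have dimension $c \in \{ 2,3 \}$, and the closed fiber is $E$ as a set. Fix a positive Cartier multiple $F$ of $E$ and write $I(t) = I \otimes \Oc(-tF)$. The sheaf $\Oc(1)$ is ample.

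\vskip 2mm
\noindent
{\it The canonical algebra.} Fix a canonical divisor $K_Y$ and any maximal order $\Cc_0$ on $Y$ which equals $\Ac$ outside $E$. For $j \in \Z$ let $\Cc_j \subset \Sigma$ be the reflexive two-sided fractional $\Cc_0$-ideal whose stalk at a prime divisor $D$ is
\[
\mathfrak{P}^{-j\, e_D \operatorname{ord}_D(K_Y+\Delta_Y)} .
\]
Then $\Cc = \bigoplus_j \Cc_j$ is a graded algebra, strongly graded in codimension one, and the reduced trace identifies $\Cc_1$ with $\sHom(\Cc_0,\omega_Y)$. Choose $r > 0$ such that $r(K_Y+\Delta_Y)$ is a Cartier divisor, with associated line bundle $L$. Then $\Cc_{j+r} = \Cc_j \otimes L$.

By a \emph{module} we will mean a graded right $\Cc$-module $I = \bigoplus I_j$ with coherent components. It satisfies $I_{j+r} = I_j \otimes L$. Its shift $I[i]$ has components $I[i]_j = I_{i+j}$.

\vskip 2mm
\noindent
{\it Slopes.} For a coherent sheaf $I$ supported on $E$, write its Hilbert polynomial as
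\[
\chi(I(t)) = \rho(I) \frac{t^{c-1}}{(c-1)!} + \delta(I) \frac{t^{c-2}}{(c-2)!} + \ldots
\]
For a module supported on $E$, define $\rho$ and $\delta$ to be those of $I_0 \oplus \ldots \oplus I_{r-1}$. Both functions are additive, and $\delta(I(t)) = \delta(I) + t\rho(I)$. If the support of $I$ has dimension less than $c-1$, then $\delta(I) \geq 0$. If $c = 3$ and the support is finite, then $\delta(I) = 0$. Finally,
\begin{equation} \label{shift}
\delta(I) - \delta(I[-1]) = \delta(I_{-1} \otimes L) - \delta(I_{-1}) = L \cdot (-F)^{c-2} \cdot [I_{-1}] \leq 0 ,
\end{equation}
where $[I_{-1}]$ is the $(c-1)$-cycle of $I_{-1}$. The inequality holds because $L^{-1}$ is nef.

Call a module supported on $E$ \emph{positive} if all its quotient modules have $\delta \geq 0$, and \emph{negative} if all its non-zero submodules have $\delta < 0$. Both classes are closed under extensions, and negative modules are pure of dimension $c-1$. The Harder-Narasimhan filtration of the sheaf $I_0 \oplus \ldots \oplus I_{r-1}$, see \cite[\S 1.6]{HL}, shows the following.
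\begin{itemize}
\item $\delta$ is bounded above on the submodules of $I$.
\item If $I$ is pure of dimension $c-1$, then $I(t)$ is positive and $I(-t)$ is negative for all large $t$.
\end{itemize}
As $\delta$ takes values in $\frac{1}{2}\Z$, there are submodules of $I$ on which $\delta$ is maximal. Let $I^+$ be one of these which is maximal for inclusion. Then $I^+$ is positive and $I/I^+$ is negative.

\vskip 2mm
\noindent
{\it The choice of $\Bc$.} The module $\Cc/\Cc(1)$ is pure because the $\Cc_j$ are reflexive. Choose $k > 0$ such that $\Cc(t)/\Cc(t+1)$ is positive for $t \geq k$ and negative for $t < -k$. Define a module $\Cc(k) \subset \Nc \subset \Cc(-k)$ by
\[
\Nc/\Cc(k) = (\Cc(-k)/\Cc(k))^+ .
\]
Taking extensions, we find that
\begin{equation} \label{window}
\Nc/\Cc(t) \ \text{is positive and} \ \Cc(-t)/\Nc \ \text{is negative for all} \ t \geq k .
\end{equation}
As $\Cc(-k)/\Nc$ is pure, the $\Nc_j$ are reflexive subsheaves of $\Sigma$. Consider the reflexive sheaves
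\[
\Wc_i = \{ a \in \Sigma~|~a \Nc_j \subset \Nc_{j+i} \ \text{for all} \ j \} \qquad \text{and put} \qquad \Bc = \Wc_0 .
\]
At a prime divisor we have $\Nc_j = u \Cc_j$ for some $u \in \Sigma^*$ independent of $j$, so $\Wc_i = u \Cc_i u^{-1}$ there. Hence $\Bc$ is a maximal order which equals $\Ac$ outside $E$, and $\Wc_1 \simeq \sHom(\Bc,\omega_Y)$.

Let $\Xi$ be a finite set of closed points of $E$, empty if $c = 2$. We claim that
\begin{equation} \label{vanish}
H^0(Y - \Xi, \Wc_i(-t)/\Wc_i) = 0 \qquad \text{for} \ i = 0,1 \ \text{and} \ t \geq 1 .
\end{equation}
By left multiplication, a non-zero section defines a non-zero module map
\[
P = \Nc/\Cc(t+k) \longrightarrow \Nc[i](-t)/\Nc[i]
\]
over $Y - \Xi$. The target is pure. So for a sufficiently high power $\mathcal{J}$ of the ideal of $\Xi$, this map extends to a module map on $\mathcal{J}P$ defined over all of $Y$. Let $P'$ be its kernel and $I \neq 0$ its image. As $P/\mathcal{J}P$ is supported on $\Xi$, we have $\delta(I) = \delta(P/P') \geq 0$ by (\ref{window}). On the other hand,
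\[
I[-i] \subset \Nc(-t)/\Nc \subset \Cc(-t-k)/\Nc .
\]
Thus (\ref{shift}) and (\ref{window}) give $\delta(I) \leq \delta(I[-i]) < 0$. This contradiction proves (\ref{vanish}).

\vskip 2mm
\noindent
{\it Cohomology.} Since $\mathcal{H}^1_E(\Bc) = \varinjlim \Bc(-t)/\Bc$, the case $i = 0$ of (\ref{vanish}) says that $\mathcal{H}^1_E(\Bc)$ has no sections over $Y - \Xi$.

We use the case $i = 1$ to show that $H^{c-1}(Y,\Bc) = 0$. By Serre vanishing, this group embeds in $H^{c-1}(Y,\Bc/\Bc(t))$ for large $t$. By duality, the latter is dual to the space of global sections of
\[
\mathcal{G} = \sHom(\Bc/\Bc(t),\omega_{tF}) ,
\]
where $\omega_{tF}$ is the dualizing sheaf of the projective scheme $tF$. This dualizing sheaf is pure, so $\mathcal{G}$ has no sections with finite support. Let $\Xi$ be the set of points of $E$ where $Y$ or $\Bc$ is not Cohen-Macaulay. It is finite, and empty if $c = 2$. Over $Y - \Xi$ we have
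\[
\mathcal{G} \simeq \sExt^1(\Bc/\Bc(t),\omega_Y) \simeq \Wc_1(-t)/\Wc_1 .
\]
Hence $H^0(Y,\mathcal{G}) = 0$ by (\ref{vanish}), and so $H^{c-1}(Y,\Bc) = 0$.

We now return to the original $X$ and $Y$. If $c = 3$, we have verified (a) and (b) of Lemma~\ref{depth} at $x$, and $f$ is an isomorphism elsewhere. If $c = 2$, we have shown that the stalk of $f_*\Bc$ at $x$ is $\Ac_x$ and that the stalk of $R^1f_*\Bc$ is zero. So $Rf_*\Bc = \Ac$ at all non-closed points. Moreover, all fibers then have dimension at most one, because $E$ is irreducible and maps onto a curve. In both cases Lemmas~\ref{depth} and~\ref{functor} finish the proof. $\hfill \qed$

\begin{remark} \label{sklyanin}
If $X$ is affine and $A = H^0(X,\Ac)$, then $\Bc$ is the sheaf associated to the blow-up algebra $\bigoplus_{t \geq 0} H^0(Y,\Bc(t))$, whose components are ideals of $A$.

For the Sklyanin algebra $A$ at a point of order $n > 1$ prime to $3$, the center is generated by $x',y',z'$ of degree $n$ and $c_3$ of degree $3$, with one relation of degree $3n$. The morphism $\pi$ of \cite{DLLB} is the blow-up with these weights. Here $\Delta_Y = 0$ and $E$ has discrepancy $2$, so the second hypothesis of Theorem~\ref{blowup} holds. The order $\Bc$ of \cite{DLLB} has sections $A[x'^{-1}]_{\geq 0}$ on the chart defined by $x'$, and similarly for $y'$ and $z'$. As the local cohomology of $A$ is concentrated in degrees $\leq -3$, the \v{C}ech complex gives $R\pi_*\Bc = A$.
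\end{remark}

\section{Minimizing derived categories}

In this section all orders are split. Let $X$ be a threefold with terminal singularities. These singularities are isolated and rational, and the reflexive sheaves $\omega^k = \Oc(kK_X)$ are Cohen-Macaulay for all $k \in \Z$, see \cite[5.18, 5.22, 5.25]{KM}. For a reflexive sheaf $P$ we write $P\omega^k$ for the reflexive hull of $P \otimes \omega^k$. For reflexive $P$ and $Q$ we have
\begin{equation} \label{dual}
\sHom(\sHom(P,Q),\omega) \simeq \sHom(Q,P\omega) ,
\end{equation}
so $\sHom(P,Q)$ is Cohen-Macaulay if and only if $\sHom(Q,P\omega)$ is.

We write $P \in \wis{add} Q$ if, Zariski locally, $P$ is a direct summand of a finite sum of copies of $Q$. For reflexive $P$ and $Q \neq 0$ this holds if and only if $\sHom(Q,P)$ is a locally projective $\sEnd(Q)$-module. If $\wis{add} P = \wis{add} Q$, then $\sEnd(P)$ and $\sEnd(Q)$ are Morita equivalent, and one is Cohen-Macaulay if and only if the other is.

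\subsection{From $\sEnd(M)$ to an order containing the canonical sheaves}
We first enlarge a given order so that it involves all the sheaves $\omega^k$.

\begin{lemma} \label{syzygy}
Let $X$ be terminal and let $G$ and $M$ be non-zero reflexive sheaves such that $\sEnd(G)$ and $\sEnd(M)$ are CM orders and $G\omega \in \wis{add} G$. Then there is a reflexive sheaf $N$, having $G$ as a direct summand, such that $\sEnd(N)$ is a CM order and $\sEnd(M) \preceq \sEnd(N)$.
\end{lemma}

\begin{proof}
Write $\sHom(G,M)$ as a quotient of a sum of line bundles. This gives a map $N_0 \to M$, where $N_0$ is a sum of twists of $G$ by line bundles, such that $\sHom(G,N_0) \to \sHom(G,M)$ is onto. Its kernel $N_1$ is reflexive. Put $N = G \oplus N_1$.

Fix a closed point $x$ and let $U$ be the punctured spectrum of $\Oc_{X,x}$. It is regular of dimension $2$, so reflexive sheaves are locally free on $U$. For reflexive $P$ and $Q$, the stalk $\sHom(P,Q)_x$ equals $\Hom_U(P,Q)$, and it is Cohen-Macaulay if and only if $\Ext^1_U(P,Q) = 0$. On $U$ we have an exact sequence
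\[
0 \longrightarrow N_1 \longrightarrow N_0 \longrightarrow M \longrightarrow 0 .
\]
Applying $\Hom_U(G,-)$ gives $\Ext^1_U(G,N_1) = 0$. Since some power of $\omega$ is invertible, we have $G\omega^{-1} \in \wis{add} G$. So $\sHom(G\omega^{-1},N_1)$ is Cohen-Macaulay, and (\ref{dual}) gives $\Ext^1_U(N_1,G) = 0$.

As $\Ext^1_U(M,M) = 0$, every map $N_1 \to M$ on $U$ extends to a map $N_0 \to M$. By the choice of $N_0$, this map lifts to an endomorphism of $N_0$. Therefore $\Hom_U(N_1,N_0) \to \Hom_U(N_1,M)$ is onto, and $\Ext^1_U(N_1,N_1)$ embeds in $\Ext^1_U(N_1,N_0) = 0$. We conclude that $\sEnd(N)$ is Cohen-Macaulay.

Consider the bimodule $P = \sHom(N,M)$. As $\Ext^1_U(N,N_1) = 0$ at every closed point,
\[
0 \longrightarrow \sHom(N,N_1) \longrightarrow \sHom(N,N_0) \longrightarrow P \longrightarrow 0
\]
is a resolution of $P$ by locally projective right $\sEnd(N)$-modules. So $R\sHom_{\sEnd(N)}(P,P)$ is represented by $\sHom(N_0,M) \to \sHom(N_1,M)$. We have seen that this map is onto, and its kernel is $\sEnd(M)$. It follows that $- \otimes^L_{\sEnd(M)} P$ preserves perfect complexes, and that its unit of adjunction is an isomorphism on $\sEnd(M)$. As in Lemma~\ref{functor}, this functor is fully faithful on $\wis{perf} \sEnd(M)$.
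\end{proof}

\begin{proposition} \label{regular}
If $\Bc$ is a split regular order on a terminal threefold $X$, then $\Ac \preceq \Bc$ for every split CM order $\Ac$ on $X$.
\end{proposition}

\begin{proof}
Write $\Bc = \sEnd(G)$. Every $\Bc$-module which is maximal Cohen-Macaulay over $\Oc_X$ is locally projective, see \cite[\S 2]{IW}. By (\ref{dual}) this applies to $\sHom(G,G\omega)$, so $G\omega \in \wis{add} G$. Lemma~\ref{syzygy} gives $\Ac \preceq \sEnd(N)$, where $G$ is a summand of $N$ and $\sHom(G,N)$ is Cohen-Macaulay. Then $N \in \wis{add} G$, so $\sEnd(N)$ is Morita equivalent to $\Bc$.
\end{proof}

\subsection{$g_*\Ec$ is Cohen-Macaulay}
Let $f : Y \to Z$ and $g : X \to Z$ be as in Theorem~\ref{flip}. We use Kawamata-Viehweg vanishing in the following form \cite[1-2-5, 1-2-6]{KMM}. If $h$ is a projective birational morphism from a terminal variety $V$, and $D$ is a $\Q$-Cartier Weil divisor with $D - K_V$ $h$-nef, then $R^ih_*\Oc(D) = 0$ for $i > 0$.

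Applied to $f$ and $D = 0$, this shows that $Z$ has rational singularities. Hence $R^1g_*\Oc_X = 0$. Applied to $g$, it gives $R^1g_*\omega^k = 0$ for $k \geq 1$. For reflexive sheaves $P$ and $Q$ on $X$ we put
\[
e(P,Q) = R^1g_*\sHom(P,Q) ,
\]
which is a sheaf of finite length on $Z$. We have shown that
\begin{equation} \label{directed}
e(\omega^j,\omega^k) = 0 \qquad \text{whenever} \ j \leq k .
\end{equation}

As $R^2g_* = 0$, the functor $e$ is right exact in each variable on sequences which split locally on $X$. Moreover, $e(P,Q) \to e(P,Q')$ is onto for any surjection $Q \to Q'$. Indeed, $P$ is locally free outside a finite set, so $\sHom(P,Q) \to \sHom(P,Q')$ has a cokernel of finite length.

A sheaf $Q$ is \emph{$g$-generated} if $g^*g_*Q \to Q$ is onto. By the base point free theorem \cite[3.24]{KM} we can fix $r > 0$ such that $\omega^r$ is invertible and $g$-generated.

\begin{lemma} \label{extension}
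For every reflexive sheaf $Q$ on $X$ there is a tower of locally split surjections
\[
\widetilde{Q} = Q_0 \longrightarrow Q_1 \longrightarrow \ldots \longrightarrow Q_r = Q
\]
with the following properties.
\begin{enumerate}
\item The kernel of $Q_k \to Q_{k+1}$ is a sum of copies of $\omega^k \otimes g^*H_k$ for a line bundle $H_k$ on $Z$. If $Q = \omega^j$, this kernel is zero for $k \geq j$.
\item $e(\widetilde{Q},Q') = 0$ if $Q' = \omega^k$ with $k \geq 0$, and also if $Q'$ is reflexive and $g$-generated.
\end{enumerate}
\end{lemma}

\begin{proof}
By descending induction on $k$ we arrange that $e(Q_k,\omega^l) = 0$ for $k \leq l < r$. Assume that $Q_{k+1}$ is given. If $e(Q_{k+1},\omega^k) = 0$, take $Q_k = Q_{k+1}$. By (\ref{directed}), this happens for all $k \geq j$ when $Q = \omega^j$.

Otherwise, choose a section of an ample line bundle $H$ on $Z$ whose non-vanishing locus $V$ is affine and contains the support of $e(Q_{k+1},\omega^k)$. Then
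\[
H^0(V,e(Q_{k+1},\omega^k)) = H^1(g^{-1}V,\sHom(Q_{k+1},\omega^k)) = \varinjlim_a H^1(X,\sHom(Q_{k+1},\omega^k \otimes g^*H^a)) .
\]
For large $a$, generators of the left hand side lift to $b$ classes on the right. These classes define a locally split extension
\[
0 \longrightarrow (\omega^k \otimes g^*H^a)^{\oplus b} \longrightarrow Q_k \longrightarrow Q_{k+1} \longrightarrow 0 .
\]
Over $V$, the connecting map $\Oc_V^{\oplus b} \to e(Q_{k+1},\omega^k)$ is onto by construction. Since $e(\omega^k,\omega^k) = 0$, we get $e(Q_k,\omega^k) = 0$. For $k < l < r$ we get $e(Q_k,\omega^l) = 0$ from the induction hypothesis and (\ref{directed}).

Thus $e(\widetilde{Q},\omega^l) = 0$ for $0 \leq l < r$. Locally on $Z$, each sheaf $Q'$ in (2) is a quotient of a sum of copies of one of these $\omega^l$. This proves (2).
\end{proof}

\begin{proposition} \label{tilting}
Let $N$ be a reflexive sheaf on $X$ such that $\sEnd(N)$ is a CM order and $\omega^k \in \wis{add} N$ for all $k$. Then there is an order $\Ec$, Morita equivalent to $\sEnd(N)$, such that $g_*\Ec$ is a split CM order on $Z$ and $\wis{perf} \Ec \simeq \wis{perf} g_*\Ec$.
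\end{proposition}

\begin{proof}
Choose a $g$-very ample line bundle $L$ such that $N \otimes L$ and $N\omega \otimes L$ are $g$-generated. Put
\[
T = \bigoplus_{j=0}^{r-1} \widetilde{\omega^j} \ \oplus \ \widetilde{N \otimes L} \ \oplus \ \widetilde{N \otimes L^2} \qquad \text{and} \qquad \Ec = \sEnd(T) .
\]
All extensions are locally split, so $\wis{add} T = \wis{add} N$. Hence $\Ec$ is a CM order, Morita equivalent to $\sEnd(N)$.

Let $i \in \{ 0,1 \}$. Locally on $Z$, the sheaf $T\omega^i$ has a locally split filtration whose factors are sheaves $\omega^k$ with $k \geq 0$ and the $g$-generated sheaves $N\omega^i \otimes L$ and $N\omega^i \otimes L^2$. By Lemma~\ref{extension} we get $e(T,T\omega^i) = 0$. In view of (\ref{dual}), this means that
\[
R^1g_*\Ec = 0 \qquad \text{and} \qquad R^1g_*\sHom(\Ec,\omega) = 0 .
\]
As $X$ and $\Ec$ are Cohen-Macaulay, Grothendieck duality now gives
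\[
R\sHom(g_*\Ec,\omega_Z^{\bullet}) \simeq Rg_*\sHom(\Ec,\omega)[3] \simeq g_*\sHom(\Ec,\omega)[3] .
\]
This complex lives in a single degree, so $g_*\Ec$ is Cohen-Macaulay. In particular it is reflexive. Because $g$ is small, it is a split maximal order.

It remains to verify the generation hypothesis of Lemma~\ref{functor}. The fibers of $g$ have dimension at most one. So $Z$ is covered by affine opens $V$ on which all the line bundles $H_k$ used above are trivial, and such that $L$ is generated by two sections over $g^{-1}V$. Work over $g^{-1}V$ and let $\mathcal{T}$ be the thick subcategory generated by $\Ec = \sHom(T,T)$.

The kernel of $\widetilde{\omega^j} \to \omega^j$ involves only the $\omega^k$ with $k < j$. By induction, $\mathcal{T}$ contains $\sHom(T,\omega^j)$ for $0 \leq j < r$. It therefore contains $\sHom(T,N) \otimes L^m$ for $m = 1,2$. The twists of the Koszul complex
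\[
0 \longrightarrow \Oc \longrightarrow L \oplus L \longrightarrow L^2 \longrightarrow 0
\]
show that $\mathcal{T}$ contains $\sHom(T,N) \otimes L^m$ for all $m \in \Z$. Since $L$ is ample and $\sHom(T,N)$ is a local projective generator, these objects are compact generators of the derived category of quasi-coherent $\Ec$-modules. Perfect complexes are compact, so they all lie in $\mathcal{T}$ by \cite[Thm.~2.1]{Ne}.
\end{proof}

\vskip 3mm
\noindent
{\bf Proof of Theorem~\ref{flip} :} The sheaf $G = \Oc \oplus \omega \oplus \ldots \oplus \omega^{r-1}$ satisfies the hypotheses of Lemma~\ref{syzygy}. Hence $\Ac \preceq \sEnd(N)$ for a sheaf $N$ as in Proposition~\ref{tilting}, and that proposition gives $\sEnd(N) \preceq g_*\Ec$. Now apply Theorem~\ref{blowup} to the CM order $g_*\Ec$ and the small morphism $f$. We obtain a split CM order $\Bc$ on $Y$ with $g_*\Ec \preceq \Bc$. $\hfill \qed$

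\subsection{The minimal model}
We need the following results of the minimal model program for threefolds projective over $S$.
\begin{itemize}
\item If a $\Q$-factorial terminal threefold is birational to a canonical threefold whose canonical divisor is nef over $S$, then finitely many divisorial contractions and flips turn it into a $\Q$-factorial terminal minimal model over $S$. See \cite{Mo} and \cite{KM}.
\item Two birational $\Q$-factorial terminal minimal models over $S$ are connected by finitely many flops. See \cite{Ko} and \cite[\S 6.2]{KM}.
\item A canonical threefold has finitely many exceptional divisors of discrepancy zero. Any set of these, possibly empty, is the set of exceptional divisors of a projective birational morphism from a $\Q$-factorial threefold. See \cite[2.36]{KM} and \cite[1.4.3]{BCHM}.
\end{itemize}

\vskip 3mm
\noindent
{\bf Proof of Theorem~\ref{main} :} In the first case, let
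\[
Y = Y_0 \dashrightarrow Y_1 \dashrightarrow \ldots \dashrightarrow Y_m = X
\]
be the given sequence. All the $Y_i$ are $\Q$-factorial and terminal. A divisorial contraction satisfies the second hypothesis of Theorem~\ref{blowup}, with $\Delta = 0$. A flip or a flop satisfies the hypotheses of Theorem~\ref{flip}. Starting from $\Ac_m = \Ac$, we thus obtain split CM orders $\Ac_i$ on $Y_i$ with
\[
\Ac = \Ac_m \preceq \Ac_{m-1} \preceq \ldots \preceq \Ac_0 .
\]
By Proposition~\ref{regular} we have $\Ac_0 \preceq \Bc$.

In the second case, take a small $\Q$-factorialization $X_0 \to X$ and then extract the divisors of discrepancy zero one at a time. This gives projective crepant morphisms
\[
X_l \longrightarrow \ldots \longrightarrow X_1 \longrightarrow X_0 \longrightarrow X
\]
with all $X_i$ $\Q$-factorial and $X_l$ terminal. Since $X_i$ is $\Q$-factorial, the exceptional locus of $X_{i+1} \to X_i$ is the extracted prime divisor, and the negative of this divisor is relatively ample \cite[2.62, 2.63]{KM}. So Theorem~\ref{blowup} applies to each of these morphisms and gives a split CM order $\Ac'$ on $X_l$ with $\Ac \preceq \Ac'$.

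Now $X_l$ is a $\Q$-factorial terminal minimal model over $S$. It is therefore obtained from $Y$ by divisorial contractions and flips, followed by flops. The first case gives $\Ac' \preceq \Bc$. For the last assertion, take $\Ac = \Oc_X$ and $\Bc = \Oc_Y$. $\hfill \qed$

\vskip 3mm

The functor just constructed is a composition of derived direct images, inverse images and tensor products with bimodules over $S$. In particular it is $R$-linear if $S = \wis{spec} R$. Recall that a noncommutative crepant resolution of a normal Gorenstein threefold $\wis{spec} R$ is a split regular order $\Lambda = \operatorname{End}_R(M)$, see \cite{VdBnc}.

\begin{corollary} \label{cor}
All varieties below are threefolds.
\begin{enumerate}
\item If $X$ and $Y$ are smooth, projective and birational and $K_X$ is nef, then $D^b(X)$ is a semi-orthogonal component of $D^b(Y)$.
\item If $X \to S$ is a projective crepant resolution, then $D^b(X)$ embeds in $D^b(Y)$ for every projective resolution $Y \to S$.
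\item If $\Lambda$ is a noncommutative crepant resolution of $\wis{spec} R$, then $D^b(\Lambda)$ is a semi-orthogonal component of $D^b(Y)$ for every projective resolution $Y \to \wis{spec} R$.
\item Let $Y \dashrightarrow X$ be a composition of Mori divisorial contractions, flips and flops. If $X$ and $Y$ have terminal quotient singularities, with associated smooth orbifolds $\mathcal{X}$ and $\mathcal{Y}$, then $D^b(\mathcal{X})$ embeds in $D^b(\mathcal{Y})$.
\end{enumerate}
\end{corollary}

\begin{proof}
The embeddings in (1) and (2) are special cases of Theorem~\ref{main}. In (1) the image is admissible because $D^b(X)$ is saturated \cite{BK}.

In (3), the ring $R$ has rational singularities by \cite{SVdB}. These are canonical because $R$ is Gorenstein. Theorem~\ref{main}, with $X = S = \wis{spec} R$, gives an $R$-linear embedding. The image $P$ of $\Lambda$ satisfies $R\Hom(P,P) = \Lambda$. As $Y$ is proper over $R$, the functor $R\Hom(P,-)$ takes $D^b(Y)$ to $D^b(\Lambda) = \wis{perf} \Lambda$. So it is right adjoint to the embedding $- \otimes^L_{\Lambda} P$, and $D^b(Y) = \langle P^{\perp}, D^b(\Lambda) \rangle$.

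In (4), the local index one covers of $X$ are smooth and $\mathcal{X}$ is the stack that they define. If $rK_X$ is Cartier, coherent sheaves on $\mathcal{X}$ are the same as coherent modules over $\sEnd(\Oc \oplus \omega \oplus \ldots \oplus \omega^{r-1})$, which is a split regular order. The same holds for $\mathcal{Y}$, and Theorem~\ref{main} applies to these two orders.
\end{proof}

\end{document}
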